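\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathbf P}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\bd}{\partial}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{The concordance group of odd-dimensional disk links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the concordance group of $m$-component disk links in each odd dimension $n\ge3$. For $m\ge 2$ it is
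$\Z^\infty\oplus(\Z/2)^\infty\oplus(\Z/4)^\infty\oplus(\Z/8)^\infty$.
A complete set of invariants is given by Witt classes of hermitian forms over finite-dimensional division algebras. The links are not assumed to be boundary links.
\end{abstract}

\maketitle

\section{Introduction}

The concordance group of knots of odd dimension $n\ge3$ was determined by Levine in two steps. In \cite{L1} he identified it with a Witt group of Seifert matrices, and in \cite{L2} he analyzed this group by means of forms over number fields. The answer is $\Z^\infty\oplus(\Z/2)^\infty\oplus(\Z/4)^\infty$ (see also \cite{Sto}). Both steps have been carried out for boundary links, where a free group $F$ takes the place of the infinite cyclic group. The first is due to Cappell--Shaneson \cite{CS}, Ko \cite{Ko}, Mio \cite{Mi} and Duval \cite{Du}. The second is due to Sheiham \cite{Sh}, who found that division algebras replace number fields and that summands of order $8$ appear.

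Cochran and Orr \cite{CO} showed that a link need not be concordant to a boundary link, so the general case requires a group larger than $F$. Le Dimet \cite{Le} introduced the concordance group $C(m,n)$ of disk links. He placed it in an exact sequence whose other terms come from the $\Gamma$-groups of the algebraic closure of $F$ and from the homotopy theory of a localized wedge of circles. As Levine points out in \cite{L5}, neither kind of term was understood well enough for a calculation. The usual course has been to map the algebraic closure to a manageable group and extract signatures or Witt classes there; see \cite{L4}, \cite{Fr}, \cite{L5} and, for classical links, \cite{Ch}, \cite{CCS}. Such invariants show that concordance groups are large, but they give no upper bound. They do not tell us whether $C(m,n)$ has odd torsion or infinitely divisible elements. Nor do they tell us whether signatures of some kind detect every element of infinite order, which is the counterpart for arbitrary links of a question about boundary links raised in \cite{L5}.

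In this note we prove that, for odd $n\ge3$ and $m\ge2$,
$$C(m,n)\cong\Z^\infty\oplus(\Z/2)^\infty\oplus(\Z/4)^\infty\oplus(\Z/8)^\infty .$$
More precisely, a disk link is determined up to concordance by finitely many Witt classes over finite-dimensional division $\Q$-algebras with involution, and their signatures determine it up to an element of order dividing $8$ (Theorems \ref{th.inj} and \ref{th.main}).

We use the Blanchfield form over the residually nilpotent algebraic closure $\bar F$. The main point is Theorem \ref{th.length}: although $\bar F$ is far from free, the modules which carry these forms make up an abelian category of finite length with finite-dimensional endomorphism rings. To prepare for it we show that $\bar F$ is a union of virtually free-by-cyclic groups. This rests on Kielak's fibering theorem \cite{Ki}. The use of that theorem to produce free-by-cyclic structures goes back to Kielak--Linton \cite{KL} and Fisher \cite{F2}, who assume a bound on cohomological dimension. The coherence argument in Section \ref{sec.groups} is that of Jaikin-Zapirain and Linton \cite{JL}. The decomposition of the Witt group, and the use of fields of level $4$ to obtain elements of order $8$, follow Sheiham \cite{Sh}.

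\section{Preliminaries}

Throughout, $n=2q-1\ge3$ and $\e=(-1)^{q+1}$. We use the smooth category and the definitions of \cite{Le}, \cite{L5}. A \emph{disk link} consists of $m$ disjoint proper $n$-disks in $D^{n+2}$ with the standard trivial link as boundary. Capping it with the trivial disk link gives its \emph{closure} in $S^{n+2}$. Concordance classes rel boundary form the abelian group $C(m,n)$, and a class is zero exactly when the closure is slice. The boundary of the exterior $X$ of a disk link contains a standard wedge $S$ of $m$ meridians. The inclusion $S\to X$ is a homology equivalence, and the free group $F=\pi_1S$ on $x_1,\dots,x_m$ normally generates $\pi_1X$.

Let $\G_r$ be the $r$-th lower central quotient of $F$, and $\tilde F=\varprojlim\G_r$. Call a subgroup $G\subset\tilde F$ \emph{admissible} if it is finitely generated, contains $F$, and is normally generated by $F$. Then $F\to G$ is an isomorphism on lower central quotients: it is onto because a normal generating set of a nilpotent group generates it, and projection to $\G_r$ is a left inverse. Two admissible subgroups generate a third. Their union is Levine's group $\bar F$ \cite{L3}. By Stallings' theorem \cite{St}, the group of a disk link, or of a concordance, maps canonically to $\tilde F$ with admissible image.

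An admissible group is generated by $F$ and elements $y_1,\dots,y_s$ satisfying equations $y_j=w_j(x,y)$, where each $w_j$ is a product of conjugates of the $x_i^{\pm1}$. By induction on $r$ such a system has only one solution in $\G_r$, so $\bar F$ is countable. Let $Y\supset S$ be the $2$-complex with these generators and relations. Then $S\to Y$ is a homology equivalence and $\pi_1Y\to G$ is onto. We write $(J_x,J)$ for the matrix of Fox derivatives of the relators $y_jw_j^{-1}$ with respect to the $x$'s and the $y$'s. The augmentation of $J$ is the identity. Modules will be left modules, and matrices act on row vectors.

Let $k$ be a field or $\Z$, and let $I$ denote an augmentation ideal. The $I$-adic completion of $kG$, or of $k\bar F$, is the Magnus ring $\Pi_k$ of power series in the noncommuting variables $x_i-1$. Since $\G_r$ is torsion-free nilpotent, $\bigcap I^j=0$ in $k\G_r$ and hence in $k\bar F$. Thus $k\bar F\subset\Pi_k$. Using this for every $k=\F_\ell$ we get
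\begin{equation}\label{eq.int}
\Q G\cap\Pi_\Z=\Z G .
\end{equation}
A \emph{Wall matrix} is a square matrix whose augmentation is invertible over $k$. It is invertible over the completion, and so injective over $k\bar F$ and over $k\G_r$.

Now let $k$ be a field. Order the groups $\G_r$ bi-invariantly, using the lexicographic order along the lower central series. Let $N_r^+$ be the ring of formal sums $\sum_{g\in\bar F}c_gg$ whose support meets each fiber of $\bar F\to\G_r$ in a finite set and has well-ordered image in $\G_r$. Define $N_r^-$ using the opposite order. These rings increase with $r$, and $N^\pm=\bigcup_rN_r^\pm$ is a division ring (compare \cite{EL}). Indeed, for large $r$ the first fiber of a non-zero element contains a single term, and then a geometric series inverts it. Each element of $N^\pm$ has an image in the Malcev--Neumann ring $k((\G_r))$ for large $r$, and the image of a non-zero element is eventually non-zero.

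For $H\subset\bar F$ let $\D_H$ be the division closure of $kH$ in $N^+$, and put $\D=\D_{\bar F}$. Elements of $\D_H$ are supported on $H$, so $\D_H$ is the unique Hughes-free division ring of $kH$ \cite{Hu}. The same remark gives two standard facts. If $H'$ is normal of finite index in $H$, then $\D_H=\D_{H'}\otimes_{kH'}kH$. If $H=K\rtimes\langle t\rangle$, then $\D_H$ is the Ore localization of the skew Laurent ring $\D_K[t^{\pm1}]=\D_K\otimes_{kK}kH$.

\begin{lemma}\label{lem.wall}
Let $b$ be a Wall matrix over $k\bar F$.
\begin{enumerate}
\item $b$ is invertible over $\D$, and over $N_r^+$ and $N_r^-$ for large $r$.
\item If $u,v,w$ are matrices over $k\bar F$ and $ub^{-1}v=w$ over $\Pi_k$, then the same holds over $\D$.
\item If $b$ is invertible over $N_r^+$, $N_r^-$ and $k\G_r$, then it is invertible over $k\bar F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $b$ is injective over the Ore domain $k\G_r$, it is invertible over the Ore field, which lies in $k((\G_r))$. A non-zero kernel vector over $N^\pm$ would remain non-zero there for large $r$.

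(2) Over $k\G_r$ choose a scalar $a\ne0$ and a matrix $u'$ with $au=u'b$. Then $aw=u'v$ in the completion of $k\G_r$, hence in $k\G_r$. So $ub^{-1}v=w$ in $k((\G_r))$ for every $r$, and therefore in $N^+$.

(3) Let $c_\pm$ be the inverses over $N_r^\pm$, and let $\mathfrak a$ be the kernel of $k\bar F\to k\G_r$. Choose $c$ over $k\bar F$ with $bc=1-e$, where $e$ has entries in $\mathfrak a$. Then
$$c_\pm=c(1+e+\dots+e^{j-1})+c_\pm e^j .$$
The ideal $\mathfrak a$ is graded by $\G_r$. Hence the part of $c_+-c_-$ in any one fiber lies in $\mathfrak a^j$ for all $j$, and so is zero. The support of $c_+=c_-$ has image in $\G_r$ which is well-ordered in both directions, so it is finite.
\end{proof}

\section{The structure of admissible groups}\label{sec.groups}

Let $G$ be admissible and fix a prime $p$. Then $G$ embeds in its pro-$p$ completion $\PP$, which is a free pro-$p$ group of rank $m$. Let $G_i$ be the intersection of $G$ with the $i$-th term of the Frattini series of $\PP$. Open subgroups of $\PP$ are free, so $G_i\to G_i/G_{i+1}$ factors through a torsion-free abelian group. Thus $G$ is residually finite rationally solvable (RFRS), with this chain as witness.

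A complex is \emph{finitely dominated} if it is chain equivalent to a bounded complex of finitely generated projectives. We quote the following result.

\begin{proposition}\label{prop.kielak}
Let $G$ be a non-trivial finitely generated RFRS group with witnessing chain $\{G_i\}$. Let $C$ be a bounded complex of finitely generated free $kG$-modules such that $\D_G\otimes C$ is acyclic. Then for some $i$ there is an epimorphism $\phi:G_i\to\Z$ such that $C$ is finitely dominated over $k[\ker\phi]$.
\end{proposition}

For $k=\Q$, Kielak \cite[Theorem 5.2]{Ki} finds $\phi$ such that $C$ is acyclic over the Novikov rings of both $\phi$ and $-\phi$. The finite index subgroup in his proof is a term of the given chain. For other fields see \cite{J} and \cite[\S5]{F1}. Acyclicity over the two Novikov rings is equivalent to finite domination, by the twisted form \cite{HS} of Ranicki's criterion.

\begin{proposition}\label{prop.fiber}
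Let $G$ be admissible and $C$ as above. There are a subgroup $G'=G_i$ and an epimorphism $\phi:G'\to\Z$, with kernel $K$, such that:
\begin{enumerate}
\item $C$ is finitely dominated over $kK$.
\item If $A\subset K$ is finitely generated, then $\phi$ takes only finitely many values on the set of $g\in G'$ with $A\cap gAg^{-1}\ne1$.
\item $K$ is free.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop.kielak} to the direct sum of $C$ and the two-term complex $J$, which is acyclic over $\D$ by Lemma \ref{lem.wall}. This gives (1), and shows that $\coker J$ is finitely generated over $kK$.

(2) The closure $\PP'$ of $G'$ in $\PP$ is its pro-$p$ completion. So $\phi$ extends to $\PP'\to\Z_p$, and it vanishes on the closure $\bar A$. By the pro-$p$ version of Marshall Hall's theorem \cite{Lu}, $\bar A$ is a free factor of an open subgroup $O\subset\PP'$. For each of finitely many coset representatives $h$ of $O$, put $A_h=O\cap h^{-1}\bar Ah$. This is a finitely generated closed subgroup of $O$. By the Kurosh theorem for such subgroups \cite{HR}, the elements $o\in O$ with $A_h\cap o\bar Ao^{-1}\ne1$ lie in finitely many double cosets $A_ho\bar A$. Since $\phi$ is constant on each of these, (2) follows by writing $g=ho$.

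(3) Consider the Cayley graph of $G$ on the generators $x_i,y_j$. Write a $1$-cycle in it as $z=(z_x,z_y)\in kG^m\oplus kG^s$. Over $\Pi_k$ the difference $z-z_yJ^{-1}(J_x,J)$ is a cycle of the form $(z',0)$. So $\sum z_i'(x_i-1)=0$, which forces $z'=0$. By Lemma \ref{lem.wall}(2),
\begin{equation}\label{eq.cycle}
z_x=z_yJ^{-1}J_x\quad\text{over }\D_G .
\end{equation}

Choose representatives of the finitely many $G'$-orbits of edges, and give the translate of a representative by $g\in G'$ the \emph{level} $\phi(g)$. Each level contains finitely many $K$-orbits. For some $c$, the $y$-edges with levels in $[-c,c]$ generate $\coker J$ over $kK$. Let $\mathcal C$ be the subgraph consisting of all vertices, all $x$-edges and these $y$-edges. Every edge of the Cayley graph differs by a cycle from a chain in $\mathcal C$, so $\mathcal C$ is connected.

Write $G'=K\rtimes\langle t\rangle$. In terms of the chosen edges, \eqref{eq.cycle} says that $z_x=z_y\Theta$ for a fixed matrix $\Theta$ over $\D_{G'}$. Let $z$ be a cycle of $\mathcal C$. Expanding $\Theta$ in $\D_K((t))$ bounds the levels of $z_x$ from below, and expanding it in $\D_K((t^{-1}))$ bounds them from above. The bounds do not depend on $z$. Hence only finitely many $K$-orbits of edges of $\mathcal C$ lie on circuits.

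Collapse each component of the union of the circuits to a point. The result is a tree on which $K$ acts with trivial edge stabilizers. The collapsed components fall into finitely many orbits. Each has a finitely generated stabilizer, because the stabilizer acts on it freely and cocompactly. So $K$ is a free product of finitely many finitely generated groups and a free group.

By the theorems of Grushko and Kurosh, $K$ therefore has finitely many conjugacy classes of non-cyclic freely indecomposable free factors, and they are finitely generated. The group $G'$ permutes these classes. If there were such a factor, it would be normalized by some $g$ with $\phi(g)\ne0$, and so by all powers of $g$. This contradicts (2).
\end{proof}

\begin{corollary}\label{cor.groups}
Let $G$ be admissible and $k$ a field.
\begin{enumerate}
\item $G$ is finitely presented, of cohomological dimension at most $2$.
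\item $\Tor_2^{kG}(\D,U)=0$ for all modules $U$, and $kG$ is coherent.
\item Finitely generated projective modules over $kG$ and $\Z G$ are stably free.
\item $S\to BG$ is a homology equivalence, and $L_{2q+2}(\Z G)=L_{2q+2}(\Z)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $G'$ and $K$ from Proposition \ref{prop.fiber}.

(1) The finitely generated free-by-cyclic group $G'$ is finitely presented \cite{FH} and has dimension at most $2$. Since $G$ is torsion-free, Serre's theorem gives the same bound for $G$.

(2) The group $\Tor_2^{kG}(\D_G,U)=\Tor_2^{kG'}(\D_{G'},U)$ is an Ore localization of $\Tor_2^{kK}(\D_K,U)$, which is zero. Now let $Q$ be the kernel of a map $kG^a\to kG^b$. It is projective by (1), and $\D\otimes Q$ embeds in $\D^a$ by the vanishing of $\Tor_2$. Write $Q$ as a summand of a free module. Finitely many elements of $Q$ span $\D\otimes Q$, so $Q$ involves only finitely many coordinates. Hence $Q$ is finitely generated.

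(3) Let $\PP''$ be the closed commutator subgroup of $\PP'$. The group $\PP/\PP''$ is torsion-free: an element $g\notin\PP'$ is non-zero in the torsion-free abelianization of $\langle g,\PP'\rangle$. Thus $G$ maps onto a torsion-free virtually abelian group with kernel $G\cap\PP''\subset K$, which is free. The preimage of a virtually cyclic subgroup is free or free-by-cyclic. Such groups satisfy the Farrell--Jones conjecture with coefficients, in $K$- and $L$-theory \cite{BKW}. So does $G$, by the virtually abelian case and the inheritance principle for extensions \cite{BFL}. This gives (3), the vanishing of the Whitehead and lower $K$-groups, and $L_*(\Z G)=H_*(BG;\mathbb L(\Z))$.

(4) By (1) and (3), the module $Q$ of integral cycles of the Cayley graph is stably free. By (2) and \eqref{eq.cycle} its rank is $s$. The map $\Z\otimes_{\Z G}Q\to\Z^{m+s}$ has kernel $H_2(G)$ and image of rank $s$, so $H_2(G)=0$. It follows that $L_{2q+2}(\Z G)=L_{2q+2}(\Z)\oplus L_{2q+1}(\Z)^m$, and the odd $L$-groups of $\Z$ vanish.
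\end{proof}

\section{Link modules}

Call a finitely presented $kG$-module $U$ \emph{torsion} if $\Tor_*^{kG}(\D,U)=0$.

\begin{proposition}\label{prop.torsion}
Let $G$ be admissible. The kernel, image and cokernel of a map between torsion $kG$-modules are torsion. Every torsion module is the cokernel of an injective square matrix.
\end{proposition}

\begin{proof}
Let $U''$ be the image of $U\to U'$. All three modules in question are finitely presented, by coherence. We have $\D\otimes U''=0$, and $\Tor_1(\D,U'')$ embeds in $\Tor_1(\D,U')=0$ because $\Tor_2$ vanishes. So $U''$ is torsion, and the long exact sequences give the same for the kernel and cokernel.

A torsion module $U$ has a finite free resolution, by Corollary \ref{cor.groups}. Apply Proposition \ref{prop.fiber} to it. Then $U$ is finitely presented over $kK$. Submodules of $kK$ are free \cite{Co}, so by splitting off free summands we can write $U=B\oplus kK^a$ with $\Hom_{kK}(B,kK)=0$. The submodule $B$ is the intersection of the kernels of all maps $U\to kK$, and hence $tB=B$.

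We claim that $B=0$. Being finitely presented, $B=kK\otimes_{kA}B_0$ for a finitely generated $A\subset K$. Also $\Hom_{kA}(B_0,kA)=0$, since this group embeds in $\Hom_{kK}(B,kK)$. For every $j$ we have
$$B=t^jB=\bigoplus_{gA\subset Kt^j}gB_0 .$$
The group $A$ permutes these summands, with stabilizers $A\cap gAg^{-1}$. For large $j$ all the stabilizers are trivial, by Proposition \ref{prop.fiber}(2). Then $B$ is a free $kA$-module, and the inclusion $B_0\subset B$ must be zero.

So $U$ is free over $kK$, and has projective dimension at most $1$ over $kG'$. Hence $\Ext^2_{kG}(U,kG)=\Ext^2_{kG'}(U,kG')=0$, and the same bound holds over $kG$. Since projectives are stably free, $U$ has a free resolution of length one. The two ranks agree because $U$ is torsion.
\end{proof}

Let $G$ be admissible or $\bar F$, and put $R=kG$. A \emph{link module} is the cokernel of a Wall matrix over $R$. We denote the category of link modules by $\LL_k(G)$.

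For admissible $G$, these are the torsion modules $U$ with $k\otimes_RU=0$. For such a module $\Tor_1^R(k,U)=0$ as well. It follows that torsion quotients and torsion submodules of link modules are link modules, so $\LL_k(G)$ is abelian. Induction to a larger group is exact and faithful, and every finite diagram in $\LL_k(\bar F)$ is induced from an admissible subgroup. So $\LL_k(\bar F)$ is abelian too.

There is an exact duality
$$U^\vee=\Ext^1_R(U,R)=\Hom_R(U,\Pi_k/R),$$
where the involution $g\mapsto g^{-1}$ makes $U^\vee$ a left module. It takes $\coker b$ to $\coker b^*$, where $b^*$ is the conjugate transpose.

\begin{theorem}\label{th.length}
Every object of $\LL_k(G)$ has finite length. If $k=\Q$, its endomorphism ring is finite-dimensional over $\Q$.
\end{theorem}

\begin{proof}
It suffices to treat $G=\bar F$. Given $U$, use Lemma \ref{lem.wall}(1) to choose $r$ with $N_r^\pm\otimes U=0$. Wall matrices are injective over $N_r^\pm$ and over $k\G_r$, so tensoring with these rings is exact on link modules. In particular $N_r^\pm\otimes U'=0$ for every subquotient $U'$ of $U$. By Lemma \ref{lem.wall}(3), a subquotient with $k\G_r\otimes U'=0$ is zero.

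A strictly ascending chain of subobjects of $U$ therefore gives a strictly ascending chain in $k\G_r\otimes U$. This module is Noetherian, so the chain is finite. The descending chain condition follows by duality.

Over $\C$, the endomorphism ring of a simple object is a division algebra of countable dimension, because $\bar F$ is countable. Such an algebra is $\C$: if $e$ were transcendental, the uncountably many elements $(e-\lambda)^{-1}$ would be linearly independent. By induction on length, all $\Hom$ groups in $\LL_\C(\bar F)$ are finite-dimensional. For $U$ defined over $\Q$, the algebra $\C\otimes\End U$ embeds in $\End(\C\otimes U)$.
\end{proof}

Let $W^\e(G)$ be the Witt group of non-singular $\e$-hermitian forms $U\cong U^\vee$ in $\LL_\Q(G)$. Theorem \ref{th.length} allows us to apply the d\'evissage of Quebbemann--Scharlau--Schulte \cite{QSS} (see also \cite{Sh}). First, a form is zero in $W^\e(G)$ only if it is \emph{metabolic}, that is, has a subobject $\Lambda=\Lambda^\perp$. Second,
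\begin{equation}\label{eq.witt}
W^\e(\bar F)\cong\bigoplus_TW^\pm(E_T),\qquad E_T=\End T .
\end{equation}
Here $T$ runs over the isomorphism classes of self-dual simple objects, and $E_T$ is a finite-dimensional division $\Q$-algebra. The involution on $E_T$ and the sign are fixed by choosing a hermitian or skew-hermitian form on $T$.

An $\e$-hermitian Wall matrix $b$ defines a non-singular form $\bd b$ on its cokernel, by reducing $\langle u,v\rangle=u(b^*)^{-1}v^*$ modulo $R$. We will need to pass from rational to integral information about $\bd b$.

\begin{lemma}\label{lem.integral}
Let $G$ be admissible, and let $P$ be the $\e$-hermitian form given by a Wall matrix $b$ over $\Z G$. Suppose that $\bd b$ is metabolic over $\Q G$. Then there are a non-singular $\e$-hermitian form $P'$ on a stably free $\Z G$-module and an isometry $P\to P'$ which becomes an isomorphism after augmentation.
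\end{lemma}

\begin{proof}
Put $R=\Z G$, let $b$ have size $d$, and identify $P$ with $R^db\subset R^d$, equipped with $\langle\ ,\ \rangle$. Let $P'\subset R^d$ be the preimage of $\Lambda=\Lambda^\perp$. The quotient $Q=R^d/P'$ has no $\Z$-torsion, and $\Q\otimes Q$ is a link module. We show that $Q$ has a resolution of length one by finitely generated projectives.

After stabilizing $b$, which does not change $Q$, we may assume that $\Q\otimes P'$ is free of rank $d$. Let the rows of $b_1$ be a basis of it lying in $P'$. Then $eb=b_2b_1$ for some positive integer $e$ and some matrix $b_2$ over $R$. If $u=vb_1\in P'$ with $v$ rational, then $ev=ub^{-1}b_2$ has entries in $\Pi_\Z$, and so in $R$ by \eqref{eq.int}. Hence $P'=\{u\in R^d: eu\in R^db_1\}$.

Thus $P'$ is reached from the free module $P_0=R^db_1$ in finitely many steps of the form $P_{i+1}=\{u:\ell u\in P_i\}$, with $\ell$ prime. The module $P_{i+1}$ is isomorphic to the kernel of $P_i\to(\F_\ell G)^d$. If $P_i$ has a finite free resolution, then the image of this map has one over $\F_\ell G$, by Corollary \ref{cor.groups}, and hence over $R$. Then $P_{i+1}$ has one too. So $Q$ has a finite free resolution $C$. Its Euler characteristic is zero, as we see over $\Q$.

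For any prime $\ell$, the complex $C/\ell$ resolves $Q/\ell$. Tensor it with the division ring $\D$ for $k=\F_\ell$. The homology vanishes in degree $0$, since $Q$ is a quotient of $\coker b$, and in degrees $\ge2$, by Corollary \ref{cor.groups}. The Euler characteristic then makes it vanish in degree $1$. So $Q/\ell$ is torsion, and by Proposition \ref{prop.torsion} it has projective dimension at most $1$ over $\F_\ell G$.

Suppose the top non-zero module $\mathcal E=\Ext^i_R(Q,R)$ had $i\ge2$. It would be finitely generated, with $\Q\otimes\mathcal E=0$ and $\mathcal E/\ell=0$ for all $\ell$. This is impossible. Hence $P'$ is finitely generated projective, and so stably free of rank $d$. The composite $P\to P'\to R^d$ is an isomorphism after augmentation, and therefore so is $P\to P'$.

By \eqref{eq.int}, $\langle P',P'\rangle\subset R$. Given a linear map $f:P'\to R$, there is a unique $v\in R^d$ with $f=\langle\,\cdot\,,v\rangle$ on $P$. The same equation holds on $P'$, because a link module has no non-zero map to $\Pi_\Q$. So the class of $v$ lies in $\Lambda^\perp=\Lambda$, and $v\in P'$. Thus $P'$ is non-singular.
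\end{proof}

\section{The Blanchfield form of a disk link}

In this section $G$ is admissible and $R=\Q G$. A connected finite complex $Z$ with a homomorphism $\pi_1Z\to G$ is \emph{good} if the image contains $F$, the map $H_1(Z)\to H_1(G)$ is an isomorphism, and $H_j(Z)=0$ for $2\le j\le 2q-1$.

\begin{lemma}\label{lem.good}
If $Z$ is good, then $H_q(Z;R)$ is a link module and there is a natural isomorphism $H^{q+1}(Z;R)\cong H_q(Z;R)^\vee$.
\end{lemma}

\begin{proof}
Choose $S\to Z$ lifting $F\subset G$. Let $C=C_*(Z,S;R)$, with homology $H_*$. Since $q\ge2$ and $H_1(S;R)=0$, we may replace $Z$ by $(Z,S)$ in the statement.

The augmented complex is acyclic in degrees $\le2q-1$. Lift a contraction in this range to a map $h$. Then $\bd h+h\bd$ consists of Wall matrices, so $\D\otimes C$ and $\Pi_\Q\otimes C$ are acyclic in the same range. By Corollary \ref{cor.groups} there are exact sequences
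$$0\to\D\otimes H_j\to H_j(\D\otimes C)\to\Tor_1(\D,H_{j-1})\to0 .$$
Hence $H_j$ is torsion for $j\le q$, and so has projective dimension at most $1$. Also $\D\otimes H_{q+1}=0$, so $\Hom(H_{q+1},R)=0$. The universal coefficient spectral sequences now show that $\Q\otimes_RH_q$ embeds in $H_q(Z,S;\Q)=0$, and that $H^{q+1}(C)=\Ext^1(H_q,R)$.
\end{proof}

If $M$ is a good closed oriented $(2q+1)$-manifold, Poincar\'e duality gives an isomorphism $H_q(M;R)\cong H_q(M;R)^\vee$. This is the \emph{Blanchfield form} of $M$. As usual, it is computed by intersecting one cycle with a chain over $\Pi_\Q$ bounded by the other, and this description shows that it is $\e$-hermitian.

\begin{lemma}\label{lem.cob}\
\begin{enumerate}
\item If $V$ is a good oriented cobordism between good manifolds, then their Blanchfield forms are equal in $W^\e(G)$.
\item Let $V$ be a compact oriented $(2q+2)$-manifold, homotopy equivalent to the wedge of $Y$ with some $(q+1)$-spheres, such that $\pi_1\bd V=\pi_1V$. Suppose that the intersection matrix $b$ of the spheres is a Wall matrix over $\Z G$. Then $\bd V$ is good, with Blanchfield form $\pm\bd b$.
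\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $i:H_q(\bd V;R)\to H_q(V;R)$ be induced by inclusion. By duality and Lemma \ref{lem.good}, the boundary map $H_{q+1}(V,\bd V;R)\to H_q(\bd V;R)$ is identified with $\pm i^\vee$. Exactness then says that $\ker i=\operatorname{im}i^\vee=(\ker i)^\perp$.

(2) The integral homology sequence of $(V,\bd V)$ shows that $\bd V$ is good. Since $J$ is injective, $H_j(Y;R)=0$ for $j\ge2$. So $H_q(V;R)=0$, and $H_{q+1}(V;R)\to H_{q+1}(V,\bd V;R)$ is the map of free modules given by $b$. Thus $H_q(\bd V;R)=\coker b$, and the description by intersections gives the form.
\end{proof}

Let $D$ be a disk link with exterior $X$, and let $X_0$ be the exterior of the trivial disk link. Then $M_D=X\cup_\bd X_0$ is the result of surgery on the closure of $D$. (A PL structure suffices here, so exotic components cause no difficulty.) It is good for every admissible $G$ containing the image of $\pi_1X$. Let $\beta(D)\in W^\e(\bar F)$ be the class of its Blanchfield form.

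By Lemma \ref{lem.cob}(1), $\beta(D)$ is a concordance invariant. We have $H_q(M_D;R)=H_q(X;R)$, and the form can be computed inside $X$. The exterior of a sum is the union of the two exteriors along a subspace homotopy equivalent to $S$, and $H_j(S;R)=0$ for $j\ge1$. So the form of a sum is the orthogonal sum, and $\beta$ is a homomorphism.

\begin{theorem}\label{th.inj}
The homomorphism $\beta:C(m,n)\to W^\e(\bar F)\cong\bigoplus_TW^\pm(E_T)$ is injective.
\end{theorem}

\begin{proof}
Suppose $\beta(D)=0$. Choose an admissible $G$ over which the Blanchfield form is metabolic. We must show that the closure $L=L_1\cup\dots\cup L_m$ is slice.

\emph{The components are slice.} Map $G$ to $\langle t\rangle$ by $x_i\mapsto t$ and $x_j\mapsto1$ for $j\ne i$. Wall matrices remain injective, so tensoring with $\Q[t^{\pm1}]$ is exact on link modules and commutes with duality. All the homology modules of $(X,S)$ are link modules, by the proof of Lemma \ref{lem.good}. Filling in the components other than the $i$-th attaches $2$-cells along circles of $S$, and does not change the relative homology. So the tensor product of our form with $\Q[t^{\pm1}]$ is the rational Blanchfield form of $L_i$, which is therefore metabolic. By \cite{L1}, \cite{L2} and \cite{Ke}, $L_i$ bounds a disk $\Delta_i$ in $D^{n+3}$. These disks need not be disjoint.

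\emph{A null-bordism.} Regard $D^{n+3}$ as a hemisphere of $S^{n+3}$, and attach the tubular neighborhoods $\Delta_i\times D^2$ abstractly to the other hemisphere. The result is immersed in $S^{n+3}$, so its boundary $M=M_D$ is stably framed.

By Corollary \ref{cor.groups}(4), $\Omega^{fr}_{n+2}(BG)=\Omega^{fr}_{n+2}(S)$. Hence the class of $M$ in this group is detected by the $m$ coordinate maps to $S^1$. Over the $i$-th circle, $M$ is framed bordant to the result of surgery on $L_i$ alone, which bounds the exterior of $\Delta_i$. So $M$ bounds a stably framed $(2q+2)$-manifold $W$ over $BG$.

The space $BG$ has finite skeleta, by Corollary \ref{cor.groups}(1). After surgery below the middle dimension, $W\to BG$ is $(q+1)$-connected. Since $BG$ has the homology of $S$, duality shows that $H_*(W,S;\Z)$ is free and concentrated in degree $q+1$. This group consists of spherical classes, and its intersection form is unimodular. Choose elements of $\pi_{q+1}W$ representing a basis. They define a quadratic form $P$ on a free $\Z G$-module \cite[\S5]{W2}, whose intersection matrix $b$ is a Wall matrix.

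\emph{The form $\bd b$ is metabolic.} The chosen spheres give a map $Y\vee\bigvee S^{q+1}\to W$ which is a homology equivalence and is onto on $\pi_1$. Since $q\ge2$, the Stallings--Wall embedding theorem \cite{W1} realizes it by a codimension zero submanifold $V\subset\operatorname{int}W$ as in Lemma \ref{lem.cob}(2). The complement of $V$ is a homology cobordism from $\bd V$ to $M$, and so is good. By Lemma \ref{lem.cob}, $\bd b$ is zero in $W^\e(G)$. Hence it is metabolic.

\emph{Surgery.} Let $f:P\to P'$ be given by Lemma \ref{lem.integral}. Since $G$ has no elements of order two, a quadratic refinement of a hermitian form over $\Z G$ amounts to a quadratic refinement of its augmentation. So $P'$ has a refinement for which $f$ is an isometry.

We now use $L_{2q+2}(\Z G)=L_{2q+2}(\Z)$. Take the boundary connected sum of $W$ with a suitable framed plumbing, and the connected sum with copies of $S^{q+1}\times S^{q+1}$. This adds the same non-singular form to $P$ and $P'$, and we can arrange that $P'$ becomes hyperbolic. The boundary is now $M\#\Sigma$, for some homotopy sphere $\Sigma$. Since $-P'$ is also hyperbolic, further copies of $S^{q+1}\times S^{q+1}$ change $P$ to $P\oplus-P'$.

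Intersections and self-intersections vanish on the graph of $f$, and a basis of the graph maps to a basis of a half-rank summand of $H_{q+1}(W;\Z)$. Represent this basis by disjoint framed embedded spheres \cite[Theorem 5.2]{W2} and do surgery on them. We obtain $W'$ with $\pi_1W'=G$ and $H_*(W',S;\Z)=0$.

Finally, attach each $\Delta_i\times D^2$ to $W'$ along $\Delta_i\times S^1$. The result is acyclic, and it is simply connected because $F$ normally generates $G$. Its boundary is $S^{n+2}\#\Sigma$ and its dimension is at least $6$, so it is a disk. The link $L$ lies in a ball of the summand $S^{n+2}$ and bounds the disjoint disks $\Delta_i\times0$. Thus $L$ is slice.
\end{proof}

\section{The computation of $C(m,n)$}

The groups $W^\pm(E_T)$ are known. For any finite-dimensional division $\Q$-algebra with involution, the Witt group is the sum of a finitely generated free abelian group, detected by signatures, and a group of exponent dividing $8$. A complete list of invariants is given in \cite{Sh}. By the \emph{signatures} of a disk link we mean those of the components of $\beta(D)$ in \eqref{eq.witt}. Our main result is the following.

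\begin{theorem}\label{th.main}
Let $n\ge3$ be odd and $m\ge2$. Then
$$C(m,n)\cong\Z^\infty\oplus(\Z/2)^\infty\oplus(\Z/4)^\infty\oplus(\Z/8)^\infty ,$$
where each exponent denotes a countably infinite direct sum. Two disk links have the same signatures if and only if eight times their difference is zero in $C(m,n)$.
\end{theorem}

\begin{proof}
By Theorem \ref{th.inj}, $C(m,n)$ is a countable subgroup of the sum of a free abelian group and a group of exponent $8$. This gives the last statement. It also shows that $C(m,n)$ is the sum of a free abelian group and its torsion subgroup, and that the latter is a direct sum of cyclic groups of orders $2$, $4$ and $8$.

Tying local knots in the first component makes the knot concordance group a direct summand. So $\Z$, $\Z/2$ and $\Z/4$ each occur infinitely often \cite{L2}, \cite{Sto}. That $\Z/8$ occurs infinitely often follows from the next lemma.
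\end{proof}

\begin{lemma}
If $m\ge2$, there are disk links $D_1,D_2,\dots$ such that $8D_j=0$ in $C(m,n)$ and the classes $4D_j$ are distinct.
\end{lemma}

\begin{proof}
Let $\mathcal O=\Z[\sqrt{-7}]$, with the \emph{trivial} involution. For $c\in\mathcal O$ consider the $\e$-hermitian matrix
$$B_c=\begin{pmatrix}c\,(x_2+\e x_2^{-1}-1-\e)&1\\ \e&x_1+\e x_1^{-1}-1-\e\end{pmatrix}$$
over $\mathcal OF$. Put $c_j=j+\sqrt{-7}$ for $j\ge1$. Compose the form $B_{c_j}$ with the map $\mathcal O\to\Z$ that takes the coefficient of $\sqrt{-7}$. This gives an $\e$-hermitian $4\times4$ Wall matrix $b_j$ over $\Z F$, which has a quadratic refinement with hyperbolic augmentation.

Attach four $(q+1)$-handles to $X_0\times[0,1]$ with this intersection form, as in \cite[Theorem 5.8]{W2} and \cite{CS}. The new end is a homology wedge with group $F$. Putting back the tubular neighborhoods of the $m$ disks turns it into a disk, so it is the exterior of a disk link $D_j$. By Lemma \ref{lem.cob}(2), with $Y=S$, we have $\beta(D_j)=\pm[\bd b_j]$.

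Since $7$ is a sum of four squares, the Pfister form $8\langle1\rangle$ is isotropic over $\Q(\sqrt{-7})$, and so hyperbolic. Thus the orthogonal sum $8b_j$ is congruent to $4b_j\oplus-4b_j$ over $\Q F$. By Theorem \ref{th.inj}, $8D_j=0$.

Suppose that $4D_j=4D_l$ with $j\ne l$, and put $b=4b_j\oplus4b_l$. Then $\bd b$ is metabolic over some admissible $G$. By Lemma \ref{lem.integral}, after adding a hyperbolic block to $b$ we have
\begin{equation}\label{eq.congr}
b=ab'a^*,
\end{equation}
where $a$ is square and $b'$ is hermitian or skew-hermitian and invertible over $\Z G$. We will contradict this with a two-dimensional representation.

Let a generator of $\Z/4$ act on $\Z$ by $-1$. Map $F$ to $\Z\rtimes\Z/4$ by sending $x_1$ to this generator, $x_2$ to $1\in\Z$, and the other $x_i$ to the identity. This extends to a map from $G$ to the pro-$2$ group $\Z_2\rtimes\Z/4$. The image has the form $A\rtimes\Z/4$, with $A\subset\Z_2$ finitely generated. Since $F$ normally generates $G$, we have $A=\Z+2A$. Therefore $A=\frac1d\Z$ for some odd $d$. We obtain a representation $\alpha$ of $G$ over $\Q[s^{\pm1}]$ with
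$$\alpha(x_1)=\Omega=\begin{pmatrix}0&1\\ \e&0\end{pmatrix},\qquad
\alpha(x_2)=\diag(t,t^{-1}),\qquad t=s^d .$$
It preserves the $\e$-symmetric bilinear form $\Omega$. So $(1\otimes\Omega)\alpha(b)$ is a \emph{symmetric} matrix, which we denote by $\hat b$, and likewise for the other $\e$-hermitian matrices.

Direct calculation gives $\det\alpha(B_c)=\pm f_c(t)$, where
$$f_c(t)=\begin{cases}1+4c(t+t^{-1}-2)&\text{if }\e=1,\\ 1-4c^2(t-t^{-1})^2&\text{if }\e=-1.\end{cases}$$
Hence $\det\hat b_j=\pm f_{c_j}f_{c_j'}$, where $c_j'=j-\sqrt{-7}$. Embed $\mathcal O$ in $\Z_2$. Hensel's lemma, applied to $t+4c(t-1)^2$ or to $t-2c(t^2-1)$, shows that $f_{c_j}$ has a simple root $t_j\ne0$ in $\Q_2$. A root of $f_c$ determines $c^2$, and the numbers $c_i^2$, $c_i'^{\,2}$ for $i\ge1$ are all distinct. So $t_j$ is a simple root of $\det\hat b_j$ and is not a root of $\det\hat b_l$.

Choose an extension $k$ of $\Q_2$ of odd degree containing a $d$-th root $s_j$ of $t_j$. Consider the second residue homomorphism $W(k(s))\to W(k)$ at $s=s_j$. The residue of $\hat b_j$ has rank one and that of $\hat b_l$ is zero. So the residue of $\hat b$ is $4\langle\gamma\rangle$ for some $\gamma\in k^\times$. This is non-zero, because $4\langle1\rangle$ is anisotropic over $\Q_2$, and remains so over $k$ by Springer's theorem.

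On the other hand $\det\hat b\ne0$, so \eqref{eq.congr} makes $\hat b$ congruent over $k(s)$ to $\hat b'$. The matrix $\hat b'$ is invertible over $k[s^{\pm1}]$, and its residue is zero. This is a contradiction.
\end{proof}

\section{Problems}

The following questions are left open by our argument.
\begin{itemize}
\item Describe the image of $\beta$ in terms of the invariants of the groups $W^\pm(E_T)$, as is done for knots in \cite{Sto}.
\item Is there an algorithm which finds the composition factors of a given link module? It would make the invariants of Theorem \ref{th.inj} effectively computable.
\item Concordance classes of links in $S^{n+2}$ are the orbits of a group action on $C(m,n)$ \cite{Le}. Can one decide, from the invariants of Theorem \ref{th.inj}, whether two classes lie in the same orbit?
\end{itemize}

\end{document}
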